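\documentclass{amsart}
\usepackage{geometry}
\usepackage{amssymb, amsmath, amsthm}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\A{\mathbb{A}}
\def\T{\mathbb{T}}
\def\O{\mathcal{O}}
\def\H{\mathcal{H}}
\def\Ad{\operatorname{Ad}}
\def\As{\operatorname{As}}
\def\tr{\operatorname{tr}}
\def\diag{\operatorname{diag}}
\def\Vol{\operatorname{Vol}}
\def\Per{\operatorname{Per}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The Refined Gross-Prasad Conjecture over Function Fields]{The Refined Gross-Prasad Conjecture for Unitary Groups over Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ be a tempered cuspidal representation of $U(n)\times U(n+1)$. Following Ichino and Ikeda, N.~Harris conjectured an exact formula for the $U(n)$-period of $\pi$ in terms of a central $L$-value and integrals of matrix coefficients. Over number fields this is now a theorem. We prove the formula over global function fields, for all $n$ and in every characteristic. The ramification is arbitrary, and endoscopic representations are allowed. The squared period is summed over the copies of $\pi$ in the cuspidal spectrum, so that no multiplicity formula is assumed. The proof compares the trace formulae of Jacquet and Rallis, using close local fields for the local part.
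\end{abstract}
\maketitle

\section{The Refined Gross-Prasad Conjecture}\label{intro}

Gross and Prasad predicted in \cite{GP} that the period of a cusp form on a pair of adjacent orthogonal groups is governed by a central $L$-value. The prediction was extended to other classical groups in \cite{GGP}. Ichino and Ikeda \cite{II} sharpened it to an identity, and N.~Harris \cite{Har} formulated that identity for unitary groups. We begin by recalling his conjecture.

Let $E/F$ be a separable quadratic extension of global fields. Write $\eta$ for its quadratic character and $\A$ for the ad\`eles of $F$. Let $V$ be a hermitian space of dimension $n\geq 1$, and let $V^\sharp=V\oplus Ee$ with $e$ of norm $1$. Up to scaling the form, every pair of adjacent hermitian spaces is of this kind. We set
$$
H:=U(V)\ \subset\ U:=U(V)\times U(V^\sharp),\qquad \Per(\varphi):=\int_{[H]}\varphi(h)\,dh,
$$
where $[H]=H(F)\backslash H(\A)$. In this section, periods and Petersson products are taken with Tamagawa measures.

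Let $\pi=\otimes_v\pi_v$ be an irreducible cuspidal representation of $U(\A)$. Let $\Pi=\Pi_n\boxtimes\Pi_{n+1}$ be its base change to $GL_n(\A_E)\times GL_{n+1}(\A_E)$. Over a function field, $\Pi$ exists by the work of V.~Lafforgue and L.~Lafforgue; see the appendix. If $\pi$ is tempered, each $\Pi_k$ is an isobaric sum of distinct cuspidal representations. Let $r$ be the total number of summands of $\Pi_n$ and $\Pi_{n+1}$. Then $2^r$ is the order of the component group of the parameter of $\pi$. Put
$$
L(s,\Pi):=L(s,\Pi_n\times\Pi_{n+1}),\qquad L(s,\Pi,\Ad):=\prod_{k=n,n+1}L(s,\Pi_k,\As\otimes\eta^k),
$$
$$
\Delta_k:=\prod_{i=1}^kL(i,\eta^i),\qquad \mathcal{L}(\pi):=\Delta_{n+1}\frac{L(1/2,\Pi)}{L(1,\Pi,\Ad)},
$$
and let $\mathcal{L}(\pi_v)$ be the local factor of $\mathcal{L}(\pi)$. Factor the inner product on $\pi$ and the measure on $H(\A)$ over the places of $F$. For tempered $\pi_v$, define
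$$
\alpha_v(x,y):=\int_{H(F_v)}\langle\pi_v(h)x,y\rangle\,dh,\qquad \alpha_v^\natural:=\mathcal{L}(\pi_v)^{-1}\alpha_v.
$$

\begin{conjecture}[\cite{Har}, Conjecture 1.3]\label{conj}
If $\pi$ is tempered and $\varphi=\otimes_v\varphi_v\in\pi$, then
$$
|\Per(\varphi)|^2=2^{-r}\mathcal{L}(\pi)\prod_v\alpha_v^\natural(\varphi_v,\varphi_v).
$$
\end{conjecture}

Harris worked over number fields. He proved the conjecture for $n=1$, and for $n=2$ when the representation of $U(3)$ is a theta lift. For general $n$, W.~Zhang \cite{Z1,Z2} proved it under local hypotheses, using the trace formulae of Jacquet and Rallis \cite{JR} and the fundamental lemma of Yun \cite{Yun}. These hypotheses were removed in stages by Beuzart-Plessis \cite{BP2}, by Beuzart-Plessis, Liu, Zhang and Zhu \cite{BLZZ}, and by Beuzart-Plessis, Chaudouard and Zydor \cite{BCZ}. This settles the conjecture over number fields.

We treat the remaining global fields. We do not assume Arthur's multiplicity formula for them, so we allow $\pi$ to occur more than once in the space of cusp forms. Choose isometric embeddings $i_1,\dots,i_m$ of $\pi$ whose images are orthogonal and span the $\pi$-isotypic space, and set
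$$
\mathcal{P}_\pi(\varphi,\varphi'):=\sum_{l=1}^m\Per(i_l\varphi)\overline{\Per(i_l\varphi')}.
$$
This form is independent of the choices.

\begin{theorem}\label{main}
Let $F$ be a global function field of any characteristic. Let $\pi$ be an irreducible cuspidal representation of $U(\A)$ which is unramified and tempered at some place.
\begin{enumerate}
\item If $\pi$ is tempered everywhere, then for all $\varphi=\otimes_v\varphi_v\in\pi$,
$$
\mathcal{P}_\pi(\varphi,\varphi)=\frac{\Delta_{n+1}}{2^r}\,\frac{L(1/2,\Pi_n\times\Pi_{n+1})}{L(1,\Pi,\Ad)}\prod_v\alpha_v^\natural(\varphi_v,\varphi_v).
$$
\item If some $\pi_v$ is not tempered, then $\mathcal{P}_\pi=0$.
\end{enumerate}
\end{theorem}

We will see that each $\alpha_v$ has rank at most one. The forms $\Per\circ i_l$ are therefore proportional to each other, and we get the following.

\begin{corollary}
Let $F$ be a function field and $\pi$ a tempered cuspidal representation. Then Conjecture \ref{conj} holds as stated for one irreducible subspace of the $\pi$-isotypic space, and $\Per$ vanishes on the orthogonal complement of that subspace.
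\end{corollary}

\begin{remark}
One expects that $m=1$, so that this complement is zero. We do not prove that. We also note that the $p$-adic results quoted in Theorem \ref{charzero} rest on the local Langlands correspondence for $p$-adic unitary groups \cite{Mok,KMSW}, as does the formula over number fields.
\end{remark}

Section \ref{localchapt} sets up the local distributions and quotes what is known about them in characteristic zero. In Section \ref{closechapt} we show that they are exactly preserved by Kazhdan's isomorphism between Hecke algebras of close local fields. This does not yet carry the local theory to characteristic $p$, because the level of a transferred test function might grow as the fields get closer. In Section \ref{identitychapt} we bound that level and deduce the local identity that we need. Section \ref{glchapt} computes the contribution of $\Pi$ on the general linear side, where the factor $2^{-r}$ appears. Section \ref{finalchapt} contains the proof of Theorem \ref{main}.

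\section{Local Integrals of Matrix Coefficients}\label{localchapt}

In Sections \ref{localchapt}--\ref{identitychapt}, $F$ is a non-archimedean local field and $E$ is either a separable quadratic extension or $F\times F$. Groups are identified with their $F$-points. Fix a non-trivial character $\psi$ of $F$ and an element $\tau\in E^\times$ of trace zero. Besides $H\subset U$, we use
$$
G:=GL_n(E)\times GL_{n+1}(E),\qquad H_1:=GL_n(E),\qquad H_2:=GL_n(F)\times GL_{n+1}(F),
$$
with $H_1$ embedded diagonally. For $g\in GL_k(F)$ put $\eta_k(g):=\eta(\det g)^{k-1}$, and let $\eta':=\eta_n\boxtimes\eta_{n+1}$.

Each of these groups gets its Haar measure from the measure on its Lie algebra which is self-dual for $\psi(\tr XY)$. For $GL_k(E)$ we use $\psi\circ\tr_{E/F}$ in place of $\psi$. The upper unipotent group $N_k$ gets the product of the self-dual measures on its entries.

\subsection{The two families of distributions}
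Harish-Chandra's function $\Xi$ on $U$ is integrable over $H$. This is the estimate proved in Proposition 2.1 of \cite{Har}, and it does not depend on the characteristic. So the form $\alpha$ of Section \ref{intro} is defined for every irreducible tempered representation $\pi$ of $U$. We call $\pi$ \emph{distinguished} if it is tempered and $\alpha\neq0$. For $f\in C_c^\infty(U)$, put
$$
J_\pi(f):=\sum_x\alpha(\pi(f)x,x),
$$
where $x$ runs over an orthonormal basis.

Now let $\Pi=\Pi_n\boxtimes\Pi_{n+1}$ be an irreducible tempered representation of $G$. We use Whittaker models for the character $\psi(\tr_{E/F}\tau\sum x_{i,i+1})$ of $N_{n+1}(E)$ and for its inverse on $N_n(E)$. The integrals
\begin{align*}
Z(W_n\otimes W_{n+1})&:=\int_{N_n(E)\backslash GL_n(E)}W_n(h)W_{n+1}(h)\,dh,\\
\beta(W_k)&:=\int_{N_{k-1}(F)\backslash GL_{k-1}(F)}W_k(h)\eta_k(h)\,dh,\\
\langle W_k,W_k'\rangle&:=\int_{N_{k-1}(E)\backslash GL_{k-1}(E)}W_k(h)\overline{W_k'(h)}\,dh
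\end{align*}
converge absolutely, and the last is an invariant inner product. We extend $\beta$ and $\langle\cdot,\cdot\rangle$ to $\Pi$ by taking products. For $f'\in C_c^\infty(G)$, put
$$
I_\Pi(f'):=\sum_WZ(\Pi(f')W)\overline{\beta(W)},
$$
again over an orthonormal basis. We call $\Pi$ \emph{hermitian} if it is tempered and the parameter of each $\Pi_k$ is conjugate self-dual of sign $(-1)^{k-1}$ in the sense of \cite{GGP}.

\subsection{Orbital integrals}
For $\delta=(\delta_n,\delta_{n+1})\in U$ put $x_\delta:=\delta_n^{-1}\delta_{n+1}$. For $\gamma\in G$ put $g_\gamma:=\gamma_n^{-1}\gamma_{n+1}$ and $x_\gamma:=g_\gamma\bar g_\gamma^{-1}$. After choosing a basis of $V$, both lie in $GL_{n+1}(E)$. Let $e^*$ be the last coordinate. We call $x$ \emph{regular} if $(x^ie)_{0\leq i\leq n}$ and $(e^*x^i)_{0\leq i\leq n}$ are bases.

Regular elements have trivial stabilizer under conjugation by $GL_n$. Two of them are conjugate if and only if they have the same characteristic polynomial and the same $e^*x^ie$. The conjugating element is then the change of basis between the two bases $(x^ie)$. By Galois descent, there is a smooth affine $F$-variety $B$ of invariants, independent of $V$, over which $U^{\rm reg}$ is an $H\times H$-torsor and $G^{\rm reg}$ is an $H_1\times H_2$-torsor. Each point of $B(F)$ comes from exactly one double coset in $G$. It also comes from exactly one double coset in $U$, for exactly one $V$. This linear algebra (see \cite{JR,Z1}) is valid over any field.

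For regular elements, define
$$
O(\delta,f):=\int_{H\times H}f(h^{-1}\delta h')\,dh\,dh',\qquad
O(\gamma,f'):=\Omega(\gamma)\int_{H_1\times H_2}f'(h_1^{-1}\gamma h_2)\eta'(h_2)\,dh_1dh_2,
$$
where
$$
\Omega(\gamma):=\eta\left(\tau^{-n(n+1)/2}\det(\bar g_\gamma)^n\det(e^*x_\gamma^i)_{0\leq i\leq n}\right).
$$
The argument of $\eta$ lies in $F^\times$. Both orbital integrals are functions on $B(F)$, the first being extended by zero. We say that $f$ and $f'$ \emph{match} if the two functions agree. If $E=F\times F$, then $G=U\times U$, and $f'$ matches
\begin{equation}\label{split}
f(g):=\int_Uf'(gy,y)\,dy.
\end{equation}

The next lemma is the argument of Ichino and Zhang in the appendix to \cite{Z1}.

\begin{lemma}\label{regular}
Suppose that $\pi$ is tempered and that $\alpha$ is positive of rank one. If $J_\pi(f)\neq0$, then $f$ has a non-zero regular orbital integral. Moreover, $J_\pi(f)\neq0$ for some $f$ supported in $U^{\rm reg}$.
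\end{lemma}
\begin{proof}
Choose $x$ with $\alpha(x,x)=1$. Since $\alpha$ has rank one,
$$
J_\pi(f)=\int_{H\times H}\int_Uf(g)\langle\pi(hgh')x,x\rangle\,dg\,dh\,dh'=\int_UO(g,f)\langle\pi(g)x,x\rangle\,dg.
$$
The triple integral converges absolutely, because $\int|f(g)|\Xi(hgh')\,dg\ll\Xi(h)\Xi(h')$. The irregular set has measure zero, so the first claim follows. The second follows by dominated convergence.
\end{proof}

\subsection{Characteristic zero}
For a representation $\rho$ of a general linear group over $E$, write $\rho^*$ for its conjugate dual.

\begin{theorem}\label{charzero}
Suppose that $F$ has characteristic zero.
\begin{enumerate}
\item Every $f\in C_c^\infty(U)$ matches some $f'\in C_c^\infty(G)$.
\item If $\pi$ is distinguished, then $\alpha$ is positive of rank one. Base change $BC$ is injective on distinguished representations. If $\Pi$ is hermitian, then $\beta$ is $(H_2,\eta')$-equivariant.
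\item There is a constant $\kappa$ with $|\kappa|=|\tau|_E^{n(n-1)/4}$ such that $f$ and $f'$ match if and only if
\begin{equation}\label{identity}
I_\Pi(f')=\kappa\sum_{BC(\pi)=\Pi}J_\pi(f)\qquad\text{for all hermitian }\Pi.
\end{equation}
The sum is over distinguished $\pi$, so it has at most one term.
\item Let $E$ be a field. If a tempered representation of a unitary group has cuspidal support $(\rho_1,\dots,\rho_t;\pi_0)$, then the cuspidal support of its base change consists of the $\rho_i$, the $\rho_i^*$, and the cuspidal support of $BC(\pi_0)$.
\end{enumerate}
\end{theorem}

Part (1) is Zhang's transfer theorem \cite{Z1}. Part (2) is contained in the local Gross-Prasad conjecture \cite{BP1} and in Theorem 2 of \cite{BP2}.

The identity in (3) is Theorem 4 of \cite{BP2}, applied to both hermitian spaces of dimension $n$; by \cite{BP1}, every hermitian $\Pi$ comes from a distinguished representation for one of them. The split case is in \cite{Z2}. The constant is computed explicitly in these papers. We use only its absolute value, which is not affected by the usual variations in the transfer factor. For the converse in (3), subtract from $f'$ a function matching $f$. All $I_\Pi$ vanish on the difference, so its orbital integrals vanish by the local trace formula of \cite{BP2}.

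Part (4) is the compatibility of semisimplified parameters with parabolic induction, which goes back to M\oe glin \cite{Moe}; see also \cite{BHN}. For all pure inner forms it follows as well from the compatibility of the correspondence with Plancherel measures \cite{CZ}, since these are multiplicative.

\section{Close Local Fields}\label{closechapt}

Now let $F=\mathbb{F}_q((\varpi))$ have characteristic $p$. We follow Deligne \cite{Del} and Kazhdan \cite{Kaz}. As in \cite{LH}, we arrange the approximating fields in a family.

\subsection{Lifting functions}
Let $F_j$ be obtained from the unramified extension of $\mathbb{Q}_p$ with residue field $\mathbb{F}_q$ by adjoining $\varpi_j=p^{1/j}$. Put $F_\infty=F$. Teichm\"uller expansions identify $\bigsqcup_{j\leq\infty}F_j$ with the locally compact space $F\times\{1,2,\dots,\infty\}$. The field operations are continuous on this space, since $\O_{F_j}/\varpi_j^j\cong\O_F/\varpi^j$.

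Write $\O_E=\O_F[\theta]$, with $\theta$ a uniformizer if $E/F$ is ramified. Lift the minimal polynomial of $\theta$ to get algebras $E_j$. Choose $\tau_j$, $\psi_j$ and $V_j$ converging to $\tau$, $\psi$ and $V$. Each variety $X$ considered so far then has a version $X_j$ over $F_j$ for large $j$. We call $\bigsqcup_{j\leq\infty}X_j$ its \emph{total space}.

Hensel's lemma holds uniformly in this family. A map which is submersive at a point of $X_\infty$ is a coordinate projection in a neighbourhood of that point in the total space. In particular, every point of $X_\infty$ is a limit of points of the $X_j$, and the quadratic characters of $E_j/F_j$ converge to $\eta$.

A function $f\in C_c^\infty(X)$ extends to a locally constant, compactly supported function on the total space. Its restrictions $f_j$, which are unique for large $j$, are the \emph{lifts} of $f$. The integral of $f_j$ equals that of $f$ for large $j$. Likewise $(f*h)_j=f_j*h_j$ for $j$ large in terms of $f$ and $h$.

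\begin{lemma}\label{orbital}
If $f_j$ and $f'_j$ match for infinitely many $j$, then $f$ and $f'$ match. If $f$ is supported in $U^{\rm reg}$, then there is an $f'$ such that $f_j$ and $f'_j$ match for all large $j$.
\end{lemma}
\begin{proof}
An element carrying one regular point to another is a regular function of the two points. So the actions on the total spaces of $U^{\rm reg}$ and $G^{\rm reg}$ are proper. The maps to the total space of $B$ are submersive. The images of $U^{\rm reg}$ for the different $V$ are thus open, and hence also closed. It follows that the orbital integrals of lifts form locally constant functions on the total space of $B$. This proves the first claim.

If $f$ has regular support, the resulting function on the total space of $B$ has compact support. Cover the support by finitely many compact open sets over which the $H_1\times H_2$-torsor is trivial. Over each of them, any locally constant function is an orbital integral. Adding up gives $f'$.
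\end{proof}

\subsection{Hecke algebras}
Let $\mathcal{G}$ be a product of general linear and unitary groups. We need a version of Kazhdan's isomorphism that is visibly compatible with lifts, so we include the proof. For general reductive groups, see \cite{Ga2}.

For a general linear group, let $K$ be the stabilizer of the standard lattice. For a unitary group, choose a Witt decomposition with hyperbolic pairs $(e_i,f_i)$ and anisotropic kernel $V_0$. Let $K$ be the stabilizer of the maximal lattice
$$
\{x\in V_0:(x,x)\in\O_F\}\oplus\bigoplus_i\left(\O_Ee_i\oplus(\theta-\bar\theta)^{-1}\O_Ef_i\right).
$$
For $m\geq1$, let $K_m\subset K$ be the subgroup acting trivially on the lattice modulo $\varpi^m$. Let $\varepsilon_m$ be the corresponding idempotent, and put $\H_m:=\varepsilon_mC_c^\infty(\mathcal{G})\varepsilon_m$. A representation has \emph{level $m$} if it has a non-zero $K_m$-fixed vector.

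Let $A^+$ be the monoid of dominant diagonal elements whose entries are powers of a fixed uniformizer (of its conjugate on the $f_i$, and $1$ on $V_0$). It is finitely generated. We have the Cartan decomposition $\mathcal{G}=\bigsqcup_{a\in A^+}KaK$; see \cite{Sat}. The Iwahori factorization of $K_m$ gives
\begin{equation}\label{mult}
\varepsilon_ma\varepsilon_m\cdot\varepsilon_mb\varepsilon_m=\varepsilon_mab\varepsilon_m\qquad(a,b\in A^+).
\end{equation}
All of this applies over $F_j$ as well, and lifting identifies $K/K_m$ with $K_j/K_{j,m}$ for large $j$. By \cite{Ber}, $\H_m$ is finite over a finitely generated central subalgebra. It is therefore noetherian and finitely presented.

\begin{proposition}\label{kazhdan}
Fix $m$. For all $j$ large in terms of $m$, there is an isomorphism $\iota_j:\H_m\to\H_{j,m}$ with
\begin{equation}\label{basis}
\iota_j(\varepsilon_mkak'\varepsilon_m)=\varepsilon_{j,m}k_ja_jk'_j\varepsilon_{j,m}\qquad(k,k'\in K,\ a\in A^+).
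\end{equation}
For each $f$ we have $\iota_j(f)=f_j$ when $j$ is large in terms of $f$. The induced bijection $\pi\mapsto\pi_j$ on irreducible representations of level $m$ preserves temperedness, cuspidal supports and unramified twists. For $\mathcal{G}=G$, it also preserves the property of being hermitian.
\end{proposition}
\begin{proof}
By \eqref{mult}, $\H_m$ is generated by the $k\varepsilon_m$ and finitely many $\varepsilon_ma\varepsilon_m$. Their lifts satisfy a given finite set of defining relations for large $j$. This defines a homomorphism $\iota_j$, which eventually agrees with lifting on any given element. Equation \eqref{mult} gives \eqref{basis}, so $\iota_j$ is onto.

For large $j$, $\iota_j$ commutes with the involution $f^*(g)=\overline{f(g^{-1})}$, as this can be checked on generators. By \eqref{basis}, it preserves the trace $f\mapsto f(1)$. So it is an isometry for the $L^2$-norm, and in particular injective. It then identifies the regular representations of the two algebras, hence also their tempered modules.

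Let $Q$ be a standard parabolic subgroup with Levi factor $M$. Take $a\in A^+$ central in $M$ and strictly dominant for $Q$. By Jacquet's lemma, the $K_m\cap M$-invariants of the Jacquet module of $\pi$ form the largest subspace of $\pi^{K_m}$ on which $\varepsilon_ma\varepsilon_m$ is invertible. For $x\in M$ and $N$ large, the Hecke operator of $xa^N$ acts there as $\varepsilon_mxa^N\varepsilon_m$, up to the modulus character. Finitely many $x$ generate the Hecke algebra of $M$. So $\pi\mapsto\pi_j$ commutes with Jacquet functors for large $j$, which gives the claim on cuspidal supports. The claim on twists follows from \eqref{basis}.

For general linear groups, $\pi\mapsto\pi_j$ corresponds on parameters to Deligne's isomorphism of truncated Weil groups; see \cite[\S7]{Ga1} and \cite[\S6]{ABPS}. That isomorphism is compatible with the extension $E/F$ \cite{Del}, so it preserves conjugate self-duality and its sign.
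\end{proof}

For large $j$ the maps $\iota_j$ for two levels are compatible, as one sees on generators.

\subsection{Comparison of the local integrals}
The statement about Whittaker functions in the next proof is a variant of a theorem of Lemaire \cite{Lem}.

\begin{proposition}\label{exact}
Fix $m$, and let $j$ be large in terms of $m$. Let $\pi$ and $\Pi$ be tempered of level $m$. Then $\alpha$ is the same form on $\pi^{K_m}$ and on $\pi_j^{K_{j,m}}$. For all $f$ and $f'$ in the Hecke algebras of level $m$,
$$
J_{\pi_j}(\iota_jf)=J_\pi(f),\qquad I_{\Pi_j}(\iota_jf')=I_\Pi(f').
$$
\end{proposition}
\begin{proof}
Choose the Witt decomposition of $V^\sharp$ to extend that of $V$. Then $A_H^+\subset A_U^+$ when $E$ is a field. In the split case this holds up to conjugation by permutation matrices. We have
$$
\alpha(x,y)=\sum_{a\in A_H^+}\Vol(K_HaK_H)\int_{K_H\times K_H}\langle\pi(a)\pi(k)x,\pi(k')y\rangle\,dk\,dk',
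$$
with probability measures on $K_H$. Choose $m'$ so that the finitely many elements $k\varepsilon_m$, $k\in K_H$, lie in $\H_{m'}$. Each integrand then involves only these elements and $\varepsilon_{m'}a\varepsilon_{m'}$, so it is preserved by \eqref{basis}. The volumes are preserved by Proposition \ref{kazhdan} for $H$. This proves the claims about $\alpha$ and $J_\pi$.

Next consider $GL_k(E)$, and let $\mathcal{W}$ be the space of all right $K_m$-invariant Whittaker functions. A function in $\mathcal{W}$ vanishes at a diagonal element $t$ unless the generic character is trivial on $t(N_k\cap K_m)t^{-1}$. Let $a_0$ be a diagonal matrix of powers of the uniformizer for which this condition is sharp on each simple root. Then $W\in\mathcal{W}$ is supported on $N_ka_0A^+K$. The Iwahori factorization gives
\begin{equation}\label{whit}
W(a_0ak)=(\varepsilon_mak\varepsilon_m\cdot W)(a_0)\qquad(a\in A^+,\ k\in K).
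\end{equation}
Let $\mathfrak{a}$ be the right ideal of those $h\in\H_m$ with $(hW)(a_0)=0$ for all $W$. By \eqref{whit}, $\mathcal{W}$ is the full dual of $\H_m/\mathfrak{a}$.

For a given $h$, membership in $\mathfrak{a}$ is the vanishing of finitely many integrals over compact subsets of $N_k$. Since $\mathfrak{a}$ is finitely generated, $\iota_j(\mathfrak{a})\subset\mathfrak{a}_j$ for large $j$. So the Whittaker model of $\Pi_j$ yields a non-zero $\H_m$-map $\Pi^{K_m}\to\mathcal{W}$. By \cite{Ber} it extends to $\Pi$, and is thus the Whittaker model of $\Pi$.

By \eqref{basis} and \eqref{whit}, corresponding Whittaker functions take the same value at $a_0ak$ and at its lift, for all $a$ and $k$ at once. Use the Iwasawa decomposition to write $Z$, $\beta$ and the inner product as series. These series agree term by term over $F$ and $F_j$.
\end{proof}

In particular, $\alpha$ is positive of rank one for distinguished $\pi$ in characteristic $p$ too, and Lemma \ref{regular} applies.

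\section{A local character identity}\label{identitychapt}

\subsection{Bounding the level}
The following lemma is a uniform version of the usual wavefront argument for spherical varieties. For $H_1$ it is close to the uniform sphericity of Aizenbud, Avni and Gourevitch \cite{AAG}, and the normal form in the proof goes back to Murase and Sugano \cite{MS}.

\begin{lemma}\label{level}
Let $E$ be a field. For each $m$ there is an $m_1\geq m$ such that the following holds for all large $j$. Given any $f'\in C_c^\infty(G_j)$, there is an $f''\in\H_{j,m_1}$ such that, for hermitian representations $\Pi$ of $G_j$,
$$
I_\Pi(f'')=\begin{cases}I_\Pi(f')&\text{if }\Pi\text{ has level }m,\\0&\text{otherwise.}\end{cases}
$$
\end{lemma}
\begin{proof}
We drop $j$ from the notation. We claim that for $i=1,2$, every $g\in G$ lies in a set $H_icaK$ with the following properties:
\begin{itemize}
\item $a$ is diagonal, and $a^{-1}(Q\cap K_m)a\subset K_m$ for a parabolic subgroup $Q$ containing the diagonal torus;
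\item $c$ lies in a compact subset $C_Q$ of the total space, at every point of which the map $H_i\times Q\to G$, $(x,y)\mapsto xcy$, is submersive.
\end{itemize}

Consider $H_1$ first. We must put a matrix in $GL_{n+1}(E)$ into normal form, using $GL_n(\O_E)$ on the left and $GL_{n+1}(\O_E)$ on the right. Let $\varpi_E$ be the uniformizer. We can make the last row $(0,\dots,0,z)$, and then the upper left block $\diag(\varpi_E^{c_1},\dots,\varpi_E^{c_n})$ with $c_1\leq\dots\leq c_n$. Let $b_i$ be the valuation of the entry $(i,n+1)$.

Adding column $i$ to the last column lowers $b_i$ to $c_i$, if it was larger. Adding a multiple of row $l$ to row $i$, and then clearing the entry $(i,l)$ with column $i$, lowers $b_i$ to $b_l+\max(0,c_i-c_l)$, if it was larger. After finitely many such steps, no further lowering is possible. Putting $d_i:=c_i-b_i$, we then have
$$
b_1\leq\dots\leq b_n,\qquad 0\leq d_1\leq\dots\leq d_n.
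$$
After scaling by units, the matrix is $t\xi t'$. Here $t=z^{-1}\diag(\varpi_E^{b_i})\in GL_n(E)$ and $t'=z\diag(\varpi_E^{d_1},\dots,\varpi_E^{d_n},1)$. The matrix $\xi$ fixes $e_1,\dots,e_n$ and sends $e_{n+1}$ to $u:=e_1+\dots+e_{n+1}$.

Take $c=(1,\xi)$ and $a=(t^{-1},t')$. Let $Q$ be the product of the lower triangular group in $GL_n$ and the stabilizer of the flag with ordered basis $e_{n+1},e_1,\dots,e_n$. By counting dimensions, submersivity means that a lower triangular $X\in\mathfrak{gl}_n$ preserving the flag with basis $u,e_1,\dots,e_n$ is zero. The image of such an $X$ lies in $E^n$, so $Xu=0$ and $X$ is upper triangular. Hence $X$ is diagonal, and $Xu=0$ forces $X=0$.

For $H_2$, we must put a lattice $\Lambda\subset E^k$ into normal form under $GL_k(F)$. Let $N\geq0$ be minimal with $\varpi_E^N\bar\Lambda\subset\Lambda$. If $N=0$, then $\bar\Lambda=\Lambda$. If $N>0$, choose $v\in\Lambda$ and a linear form $\ell:\Lambda\to\O_E$ with $\ell(w)=1$, where $w:=\varpi_E^N\bar v$. The form $\ell'(x):=\overline{\ell(\varpi_E^N\bar x)}$ is integral, $\ell'(v)=1$, and $\ell'(w)$ is not a unit. So $\Lambda$ is the direct sum of $\O_Ev\oplus\O_Ew$ and a lattice in $\ker\ell\cap\ker\ell'$. The latter subspace is stable under conjugation. By induction,
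$$
\Lambda=\Lambda_0\oplus\bigoplus_{i=1}^t\left(\O_Ev_i\oplus\O_E\varpi_E^{N_i}\bar v_i\right),\qquad\bar\Lambda_0=\Lambda_0,\quad N_1\geq\dots\geq N_t>0.
$$
Let $c$ have as columns $v_1,\dots,v_t$, then a basis of $\Lambda_0$, then $\bar v_t,\dots,\bar v_1$. Let $a=\diag(1,\dots,1,\varpi_E^{N_t},\dots,\varpi_E^{N_1})$, and let $Q$ be upper triangular of type $(1^t,k-2t,1^t)$.

The group $cQc^{-1}$ is opposite to its conjugate. Since $\bar X=(X+\bar X)-X$, its Lie algebra and $\mathfrak{gl}_k(F)$ span $\mathfrak{gl}_k(E)$, which gives submersivity. The lattice $c\O_E^k$ is stable under conjugation. After acting by $GL_k(F)$, its fixed part is $\O_F^k$. Then
$$
\O_E^k\subset c\O_E^k\subset(\theta-\bar\theta)^{-1}\O_E^k,
$$
because $(\theta-\bar\theta)x=\tr(\theta x)-\bar\theta\tr(x)$. So $c$ lies in a fixed compact set of matrices of this shape. This proves the claim.

By compactness and Hensel's lemma, there is an $m'$, independent of large $j$, with
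$$
cK_{m'}\subset H_i^0\,c\,(Q\cap K_m)\qquad(c\in C_Q).
$$
Here $H_1^0=H_1$ and $H_2^0=\ker\eta'$. Let $\ell$ be $Z$ if $i=1$ and $\beta$ if $i=2$. For $W\in\Pi^{K_m}$, the vector $aW$ is fixed by $Q\cap K_m$. Hence $\ell(caW)=\ell(c\varepsilon_{m'}aW)$. Choose $m_1\geq m$ with $K_{m_1}\subset cK_{m'}c^{-1}$ for all $c$. We find that for all $g,g'\in G$ there are $h,h'\in\H_{m_1}\varepsilon_m$, independent of $\Pi$, such that
$$
Z(gW)=Z(hW),\qquad\beta(g'W)=\beta(h'W)\qquad(W\in\Pi^{K_m}).
$$
Thus $I_\Pi(g\varepsilon_mg'^{-1})=I_\Pi(hh'^*)$.

Finally, project $f'$ to the Bernstein components of level $m$. By \cite{Ber}, the projection is a linear combination of elements $g\varepsilon_mg'^{-1}$. Replacing each by $hh'^*$ gives $f''$.
\end{proof}

\subsection{The identity in characteristic $p$}

\begin{theorem}\label{local}
Let $F$ have characteristic $p$. There are a constant $\kappa$ with $|\kappa|=|\tau|_E^{n(n-1)/4}$ and an injection $BC$ from distinguished representations of $U$ to hermitian representations of $G$, with the following properties.
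\begin{enumerate}
\item Every $f\in C_c^\infty(U)$ matches some $f'$ for which \eqref{identity} holds.
\item Suppose that $E$ is a field, and that $\pi$ lies in the Bernstein component $\mathfrak{s}$ and has cuspidal support $(\rho_i;\pi_0)$. Then the cuspidal support of $BC(\pi)$ consists of the $\rho_i$, the $\rho_i^*$, and a part depending only on $\mathfrak{s}$.
\item Suppose that $E=F\times F$. Then every tempered $\pi$ is distinguished, $BC(\pi)=\pi\boxtimes\pi^\vee$, and \eqref{identity} holds for all pairs as in \eqref{split}.
\end{enumerate}
\end{theorem}
\begin{proof}
In the split case, \eqref{split} is preserved by lifting. So \eqref{identity} follows from Theorem \ref{charzero} and Proposition \ref{exact}. Since $Z$ and $\beta$ are non-zero, every tempered $\pi$ is distinguished. From now on $E$ is a field.

We first construct $BC$. Let $\mathfrak{s}$ be a component containing a distinguished $\pi$. By Lemmas \ref{regular} and \ref{orbital}, there are $f$ and $f'$ whose lifts match and such that $J_\pi(f)\neq0$. For large $j$, we get
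\begin{equation}\label{nonzero}
I_{BC(\pi_j)}(f'_j)=\kappa_jJ_\pi(f)\neq0.
\end{equation}
So the level of $BC(\pi_j)$ is bounded independently of $j$. By Theorem \ref{charzero}(4), the same holds for $BC(\pi_{0,j})$. This representation is induced from conjugate self-dual discrete series. Over $F$ there are only finitely many of these of a given level. We may thus pass to a subsequence of the $j$ along which all the $BC(\pi_{0,j})$ correspond to one representation over $F$. There are countably many $\mathfrak{s}$, so a diagonal subsequence works for all of them. We use only this subsequence from now on.

By Theorem \ref{charzero}(4) and Proposition \ref{kazhdan}, the cuspidal support of $BC(\pi_j)$, carried back to $F$, has the form stated in (2). It is independent of $j$, for all distinguished $\pi\in\mathfrak{s}$ and all $j$ large in terms of $\mathfrak{s}$. A tempered representation of $G$ is determined by its cuspidal support. So there is a hermitian $BC(\pi)$ with $BC(\pi)_j=BC(\pi_j)$ for all these $j$. Injectivity follows from Theorem \ref{charzero}(2). By \eqref{nonzero} and Proposition \ref{exact}, $\kappa_j$ is eventually a constant $\kappa$.

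Now let $f\in\H_m$. Only finitely many components of $U$ have level $m$. So there is an $m_0$ such that $BC(\pi)$ has level $m_0$ for every distinguished $\pi$ of level $m$. Let $m_1$ be given by Lemma \ref{level} for $m_0$. Choose $j_0$ so that all the comparisons above hold at these levels for every $j\geq j_0$.

Over $F_{j_0}$, choose a function matching $\iota_{j_0}f$. By \eqref{identity}, $I_\Pi$ vanishes on it unless $\Pi$ has level $m_0$. Lemma \ref{level} therefore gives an $f''\in\H_{j_0,m_1}$ such that $(\iota_{j_0}f,f'')$ satisfies \eqref{identity}. Put $f':=\iota_{j_0}^{-1}f''$. By Proposition \ref{exact}, \eqref{identity} holds for $(f,f')$ over $F$. For the same reason it then holds for $(\iota_jf,\iota_jf')$ over every $F_j$ with $j\geq j_0$. By Theorem \ref{charzero}(3), these pairs match. For large $j$ they are the lifts of $f$ and $f'$, so $f$ and $f'$ match by Lemma \ref{orbital}.
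\end{proof}

\subsection{The unramified case}
Suppose that $E/F$ and $\psi$ are unramified, that $\tau$ is a unit, that $V$ has an orthonormal basis, and that $q>n$. In this subsection we rescale all measures so that the groups of integral points have volume one.

\begin{proposition}\label{unram}
The characteristic functions of $U(\O_F)$ and $G(\O_F)$ match. If $\pi$ is unramified and tempered, and $x$ is a spherical unit vector, then $\alpha(x,x)=\mathcal{L}(\pi)$.
\end{proposition}
\begin{proof}
By Lemma \ref{orbital} and Proposition \ref{exact}, we may assume that $F$ has characteristic zero. Both claims are then well known for odd $p$; the second is Theorem 2.12 of \cite{Har}. The following argument covers $p=2$ as well.

For the first claim we may take $E$ to be a field. The orbital integrals count integral conjugates of $x=x_\delta$ or $x=x_\gamma$, with signs in the second case. They vanish unless the characteristic polynomial of $x$ is integral. Since $q>n$, there is then a $\zeta\in E$ of norm one such that $\det(x-\zeta)$ is a unit. Put
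$$
y:=\theta+(\theta-\bar\theta)\zeta(x-\zeta)^{-1}.
$$
Then $y$ is self-adjoint if $x=x_\delta$, and has entries in $F$ if $x=x_\gamma$. We also have $\O_E[y]=\O_E[x]$. So the orbital integrals and the transfer factor become those of the Lie algebra version of the fundamental lemma, evaluated at $y$. That version is Theorem 1 of \cite{BP3}, which holds for every $p$.

For the second claim, apply \eqref{identity} to this pair. The unramified values of $Z$, $\beta$ and $\langle\cdot,\cdot\rangle$ are Rankin-Selberg and Asai $L$-factors \cite{Fli}. For the measures of Section \ref{localchapt}, the groups $H(\O_F)$ and $U(\O_F)$ have volumes $\Delta_n^{-1}$ and $(\Delta_n\Delta_{n+1})^{-1}$. The identity thus reads
$$
\frac{L(1/2,\Pi)}{L(1,\Pi,\Ad)}=\kappa\,\Delta_{n+1}^{-1}\alpha(x,x).
$$
The left side is positive, $\alpha(x,x)\geq0$, and $|\kappa|=1$. The claim follows.
\end{proof}

\section{Periods on General Linear Groups}\label{glchapt}

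From now on $F$ is a global function field. Fix a non-trivial character $\psi$ of $\A/F$ and $\tau\in E^\times$ of trace zero. We call $\Pi=\Pi_n\boxtimes\Pi_{n+1}$ a \emph{discrete parameter} if each $\Pi_k$ is an isobaric sum of distinct cuspidal representations $\rho$, each conjugate self-dual of sign $(-1)^{k-1}$. The last condition means that $L(s,\rho,\As\otimes\eta^{k-1})$ has a simple pole at $s=1$. Fix such a $\Pi$, with $r$ summands in all. It is tempered everywhere by \cite{LL}.

Let $S$ be a non-empty finite set of places outside which $\Pi$ is unramified and the hypotheses of Proposition \ref{unram} hold. Ad\`elic groups are given the \emph{$S$-measure}. This is the product of the measures of Section \ref{localchapt} at $v\in S$ and the measures with integral points of volume one at $v\notin S$. Unipotent groups then have covolume one.

Fix a compact open subgroup $K=K_S\prod_{v\notin S}G(\O_v)$. Let $\T$ be the tensor product of the spherical Hecke algebras of $G$ at the split places outside $S$. Write $T(\Pi)$ for the eigenvalue of $T\in\T$ on $\Pi$. These eigenvalues determine an isobaric representation, since the places of $E$ that are split over $F$ have density one. For a test function $f'$, put $\mathcal{K}_{f'}(x,y):=\sum_{\gamma\in G(F)}f'(x^{-1}\gamma y)$.

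\begin{proposition}\label{linear}
There is a $T_0\in\T$ with $T_0(\Pi)=1$ and the following property. Let $f'=f'_S\otimes T$, where $f'_S$ is bi-invariant under $K_S$, and $T$ is a multiple of $T_0$ with $T(\Pi)=1$. Then $\vartheta(y):=\int_{[H_1]}\mathcal{K}_{f'}(h,y)\,dh$ has compact support on $[G]$, and
$$
\int_{[H_2]}\vartheta(y)\eta'(y)\,dy=\frac{1}{2^r}\frac{L^S(1/2,\Pi)}{L^S(1,\Pi,\Ad)}\,I_{\Pi_S}(f'_S).
$$
\end{proposition}

Over number fields this is the main spectral result of \cite{BCZ}. Our proof is modelled on the second proof given there, by zeta integrals. The idea of isolating $\Pi$ by multipliers comes from \cite{BLZZ}. Over function fields, Hecke operators suffice.

\subsection{Multipliers}
Let $\mathcal{C}$ be the space of compactly supported functions on $[G]/K$. We use the same notation for each factor $GL_k$ of $G$. A statement holds for $\varphi$ \emph{near $\Pi$} if it holds for all $\varphi\in T\mathcal{C}$, for some $T$ with $T(\Pi)=1$.

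We use the theory of Eisenstein series in \cite{MW}. Up to unramified twist, only finitely many cuspidal representations $\rho=\boxtimes_{i=1}^t\rho_i$ of standard Levi subgroups occur at level $K$. We take $\rho$ unitary. The twists $\boxtimes\rho_i|\det|_E^{\lambda_i}$ are parametrized by the torus $X=(\C/\frac{2\pi i}{\log q_E}\Z)^t$, where $q_E$ is the order of the constant field of $E$. Write $I_\lambda$ for the induced representation, and $d\lambda:=\prod_id\lambda_i/2\pi i$.

The space $\mathcal{C}$ is spanned by the pseudo-Eisenstein series
\begin{equation}\label{pseudo}
\varphi=\int_{\operatorname{Re}\lambda=\lambda_0}\operatorname{Eis}(\phi_\lambda,\lambda)\,d\lambda,
\end{equation}
where $\lambda_0$ is very dominant and $\phi_\lambda\in I_\lambda^K$ is a regular function on $X$. Indeed, a function orthogonal to all of these has no cuspidal components, and so is zero. An element $T\in\T$ acts on \eqref{pseudo} by multiplying $\phi_\lambda$ by $T(I_\lambda)$.

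Let $\Sigma\subset X$ be the set of $\lambda$ with $I_\lambda\cong\Pi$. It is finite, and $\operatorname{Re}\lambda=0$ on it. The ring of regular functions on $X$ is finite over $\T$, so closed subsets of $X$ have closed image in $\operatorname{Spec}\T$. This gives the following principle:
\begin{itemize}
\item[$(*)$] If $Y\subset X$ is a closed subvariety disjoint from $\Sigma$, then some $T$ with $T(\Pi)=1$ vanishes on $Y$.
\end{itemize}
Near $\Pi$ we may therefore discard every $\rho$ for which $\Sigma$ is empty. We may also clear any polar divisor of a given rational function on $X$, provided that it misses $\Sigma$.

The Whittaker function $W_\lambda$ of $\operatorname{Eis}(\phi_\lambda,\lambda)$ is a product of three terms. These are the Jacquet integrals at $S$, the normalized spherical Whittaker function outside $S$, and $\prod_{i<l}L^S(1+\lambda_i-\lambda_l,\rho_i\times\rho_l^\vee)^{-1}$. In the last product, $i$ and $l$ belong to the same factor $GL_k$. That product is finite and non-zero on $\Sigma$. So for $\varphi$ near $\Pi$, we may assume that $W_\lambda$ is regular on $X$. The Whittaker function of $\varphi$ is then
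\begin{equation}\label{wphi}
W_\varphi=\int W_\lambda\,d\lambda,
\end{equation}
along any contour with $\operatorname{Re}\lambda$ constant.

A subscript $S$ on $Z$, $\beta$ or $\langle\cdot,\cdot\rangle$ denotes the product of the local integrals over $v\in S$. By \eqref{mult} and \eqref{whit}, their values on $W_\lambda$ are sums of geometric series of matrices. So they are rational in $\lambda$, with a denominator depending only on $K$. By temperedness they have no poles on $\operatorname{Re}\lambda=0$.

\subsection{Unfolding}
Let $P_k\subset GL_k$ be the stabilizer of the row vector $e_k=(0,\dots,0,1)$. The Schwartz functions $\Phi$ below are assumed to be standard outside $S$. Let $\Psi$ be a $K$-invariant automorphic form on $GL_k(\A_E)$ with the Hecke eigenvalues of $\Pi_k$.

\begin{lemma}\label{unfold}
For $\varphi$ near $\Pi$, and for all $\Phi$ and $\Psi$,
\begin{align*}
\int_{P_k(F)\backslash GL_k(\A)}\varphi(g)\Phi(e_kg)\eta_k(g)|\det g|\,dg&=\int_{N_k(\A)\backslash GL_k(\A)}W_\varphi(g)\Phi(e_kg)\eta_k(g)|\det g|\,dg,\\
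\int_{P_k(E)\backslash GL_k(\A_E)}(\varphi\overline\Psi)(g)\Phi(e_kg)|\det g|_E\,dg&=\int_{N_k(\A_E)\backslash GL_k(\A_E)}(W_\varphi\overline{W_\Psi})(g)\Phi(e_kg)|\det g|_E\,dg,\\
\int_{[H_1]}\varphi(h)\,dh&=\int_{N_n(\A_E)\backslash GL_n(\A_E)}W_\varphi(h)\,dh.
\end{align*}
Here $\varphi$ is a function on $GL_k(\A_E)$ in the first two lines, and on $G(\A)$ in the third.
\end{lemma}
\begin{proof}
Consider the first line. Let $N^d$ be the unipotent radical of the parabolic subgroup of type $(d,1,\dots,1)$. Let $\varphi^d$ be the Fourier coefficient of $\varphi$ along $N^d(\A_E)$ for the generic character. Let $\varphi_d$ be the coefficient for the same character made trivial on the root $(d,d+1)$. Thus $\varphi^k=\varphi$ and $\varphi^1=W_\varphi$. Also, $\varphi_d$ is a partial Whittaker coefficient of the constant term along the parabolic subgroup of type $(d,k-d)$.

By Fourier expansion, the average of $\varphi^{d+1}$ over the copy of $(\A/F)^d$ in column $d+1$ is
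$$
\varphi_d(g)+\sum_{\gamma\in P_d(F)\backslash GL_d(F)}\varphi^d(\gamma g).
$$
So the two sides differ by the sum, over $1\leq d<k$, of
$$
R_d(\varphi):=\int_{GL_d(F)N^d(\A)\backslash GL_k(\A)}\varphi_d(g)\Phi(e_kg)\eta_k(g)|\det g|\,dg.
$$

To justify this, write $g=\diag(h,t_{d+1},\dots,t_k)g_0$ with $g_0$ in the maximal compact subgroup. The generic character and $\Phi$ confine the $t_i$ to a compact subset of $\A$. Since $\varphi$ has compact support, $|\det g|$ is bounded above and below, and the subbundles of the vector bundle defined by $h$ have degrees bounded above. In particular $|\det h|$ is bounded above. Hence the $|t_i|$ and $|\det h|$ are also bounded below. So the $t_i$ stay in a compact subset of $\A^\times$, and $h$ stays in a compact subset of $[GL_d]$. The same bounds apply to the sum over $\gamma$, which is locally finite. All the integrals therefore converge absolutely.

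In these coordinates, the Haar measure contributes $|\det h|^{-(k-d)}$. This is exactly the factor which normalizes the constant term, since $|\det h|_E=|\det h|^2$. So the integral over $h$ pairs the normalized constant term with $\eta_k(h)|\det h|$. Choose a split place $v\notin S$. Let $D$ be translation by the scalar $\varpi_v\in GL_d(F_v)$, viewed in the spherical Hecke algebra of the Levi subgroup. Then the integral over $h$ vanishes on the image of $D-q_v^d$.

Under the Satake isomorphism, the product of the Weyl conjugates of $D-q_v^d$ is an element $T\in\T$. It acts on the constant term through a multiple of $D-q_v^d$, so $R_d(T\varphi)=0$. Since $\Pi_v$ is tempered, the conjugates of $D$ have absolute value one at its Satake parameter. Hence $T(\Pi)\neq0$. This proves the first line.

For the other two lines, expand both factors along the same columns, now over $E$. The extra terms are integrals over $GL_d(E)\backslash GL_d(\A_E)$ of a product of two normalized constant terms. They converge for the same reason. The weight is $|\det h|_E$ in the second line, where $1\leq d<k$. It is $|\det h|_E^{1/2}$ in the third, where $1\leq d\leq n$. Letting $D$ translate both factors, we use $D-q_v^{2d}$ and $D-q_v^d$ respectively. In the second line, the resulting Hecke operator acts on $\overline\Psi$ through its eigenvalues, and so reduces to an operator on $\varphi$.
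\end{proof}

\subsection{The Flicker-Rallis period}
For $W$ in the Whittaker model of $\Pi_S$, let $\Psi_W$ be the Eisenstein series in $\Pi$ whose Whittaker function is $W$ times the normalized spherical one.

\begin{lemma}\label{flicker}
For $\varphi$ near $\Pi$,
$$
\int_{[H_2]}\varphi\,\eta'=\frac{1}{2^rL^S(1,\Pi,\Ad)}\sum_W\beta_S(W)\int_{[G]}\varphi\,\overline{\Psi_W},
$$
where $W$ runs over an orthonormal basis of $\Pi_S^{K_S}$.
\end{lemma}
\begin{proof}
Both sides factor, so we work with one $GL_k$, and $\Pi_k$ has $t$ summands. Let $\varphi$ be as in \eqref{pseudo}. Take $\Phi_S$ supported very close to $e_k$, with integral one. Let $z$ tend to $0$ in $F_v^\times$, for some $v\in S$. By Poisson summation,
$$
|\det zg|\sum_{0\neq x\in F^k}\Phi(xzg)=1
$$
on the support of $\varphi$, once $z$ is small. Apply Lemma \ref{unfold} to $\Phi(z\,\cdot)$. Then insert \eqref{wphi} with all $\operatorname{Re}\lambda_i$ equal to a large $c$, so that everything converges absolutely. The local integral at $S$ is $\beta_S(W_\lambda)$, by the choice of $\Phi_S$. With the unramified computation of \cite{Fli}, we obtain
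$$
\int_{[GL_k]}\varphi\,\eta_k=\int_{\operatorname{Re}\lambda_i=c}\omega_\lambda(z)^{-1}L^S(1,I_\lambda,\As\otimes\eta^{k-1})\,\beta_S(W_\lambda)\,d\lambda,
$$
where $\omega_\lambda$ is the central character of $I_\lambda$. The $L$-function here is
$$
\prod_iL^S(1+2\lambda_i,\rho_i,\As\otimes\eta^{k-1})\prod_{i<l}L^S(1+\lambda_i+\lambda_l,\rho_i\times(\rho_l^*)^\vee).
$$

Since $\Pi_k$ is discrete, the only polar divisors through a point $\mu\in\Sigma$ are the hyperplanes $\lambda_i=\mu_i$, and these are simple. By $(*)$, we may assume that there are no other poles. We may also assume that the iterated residue vanishes at the finitely many points outside $\Sigma$ where $t$ of these hyperplanes meet.

Move each contour to $\operatorname{Re}\lambda_i=-c$. Every term in which a contour remains is bounded by a positive power of $|z|$, and so disappears as $z\to0$. On $\Sigma$ we have $\omega_\lambda(z)=1$. Each residue is taken in $\lambda_i$, while the argument of the $L$-function is $1+2\lambda_i$, so each contributes a factor $1/2$. Put $W_0:=\sum_{\mu\in\Sigma}W_\mu$, and let a star denote the leading coefficient at $s=1$. We get
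$$
\int_{[GL_k]}\varphi\,\eta_k=2^{-t}L^{S,*}(1,\Pi_k,\As\otimes\eta^{k-1})\,\beta_S(W_0).
$$

Now repeat the argument with the second line of Lemma \ref{unfold}. The $L$-function is now $\prod_iL^S(1+\lambda_i,\rho_i\times\Pi_k^\vee)$, so no factor $1/2$ occurs. We get
$$
\int_{GL_k(E)\backslash GL_k(\A_E)}\varphi\,\overline{\Psi_W}=L^{S,*}(1,\Pi_k\times\Pi_k^\vee)\,\langle W_0,W\rangle_S.
$$
The lemma follows, because $L(s,\Pi_k\times\Pi_k^\vee)=L(s,\Pi_k,\As)L(s,\Pi_k,\As\otimes\eta)$.
\end{proof}

\subsection{Proof of Proposition \ref{linear}}
For $\varphi\in\mathcal{C}$ we have $\int_{[G]}\vartheta\varphi=\int_{[H_1]}R(f')\varphi$, where $R$ is right convolution. Let $\varphi$ be as in \eqref{pseudo}. If $T$ is sufficiently divisible, then Lemma \ref{unfold}, equation \eqref{wphi} and the unramified Rankin-Selberg integral give
\begin{equation}\label{rs}
\int_{[G]}\vartheta\varphi=\int T(I_\lambda)L^S(1/2,I_\lambda)\,Z_S\big(I_\lambda(f'_S)W_\lambda\big)\,d\lambda.
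\end{equation}
The $L$-function has no pole on $\operatorname{Re}\lambda=0$. So by $(*)$ we may assume that the integrand is a linear form in $\phi_\lambda$ whose coefficients are Laurent polynomials on $X$.

It follows that each cuspidal component of each constant term of $\vartheta$ is supported in finitely many degrees. Here the degree of an element of a Levi subgroup is the list of the degrees of the determinants of its blocks. A function is determined by its cuspidal components. So the constant term $\vartheta_Q$ is supported in finitely many degrees, for every standard parabolic subgroup $Q$, including $G$.

On a Siegel set, $\vartheta$ equals $\vartheta_Q$ wherever the simple root attached to a maximal $Q$ is large \cite[I.2.7]{MW}. If the total degree is bounded and that root is large, then the degree along $Q$ is large, and $\vartheta_Q$ vanishes. Hence $\vartheta$ has compact support.

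We may now insert \eqref{pseudo} on the left side of \eqref{rs} and compare Laurent coefficients. Evaluating at a point of $\Sigma$ gives
$$
\int_{[G]}\vartheta\,\Psi_W=L^S(1/2,\Pi)\,Z_S(\Pi_S(f'_S)W).
$$
Multiplying $T$ by a further $T_1$ replaces $\bar\vartheta$ by $T_1^*\bar\vartheta$, and $T_1^*(\Pi)=\overline{T_1(\Pi)}$. So we can arrange for Lemma \ref{flicker} to apply to $\bar\vartheta$. Take complex conjugates there, noting that $L^S(1,\Pi,\Ad)$ is real by Proposition \ref{positive}, and substitute the last equation. This proves the proposition. \qed

\section{The Refined Gross-Prasad Conjecture for $U(n)\times U(n+1)$}\label{finalchapt}

\subsection{The Setup}
Let $\pi$ be a cuspidal representation of $U(\A)$ whose base change $\Pi$ is a discrete parameter. By Proposition \ref{discrete}, this is so under the hypothesis of Theorem \ref{main}. Choose $S$ as in Section \ref{glchapt}, so that $\pi$ is spherical for $U(\O_v)$ outside $S$. We also require $S$ to contain a split place $u$ at which $\pi$ is unramified. Identify $\pi_S$ with the space of vectors in $\pi$ that are spherical outside $S$. Let $\mathcal{P}^S_\pi$ be the form $\mathcal{P}_\pi$ on this space, computed with $S$-measures.

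At each place, $BC$ denotes the map of Theorem \ref{local}. We do not yet know that it agrees with the global base change.

\begin{proposition}\label{compare}
If $\pi_v$ is distinguished and $BC(\pi_v)=\Pi_v$ for every $v\in S$, then
$$
\mathcal{P}^S_\pi=C\bigotimes_{v\in S}\alpha_v,\qquad C:=\frac{1}{2^r}\frac{L^S(1/2,\Pi)}{L^S(1,\Pi,\Ad)}.
$$
Otherwise $\mathcal{P}^S_\pi=0$.
\end{proposition}
\begin{proof}
Take any $f_S=\otimes_{v\in S}f_v$ such that $f_u$ has regular support. Choose $f'_v$ by Theorem \ref{local}. Using \eqref{split}, we can give $f'_u$ regular support as well. Fix a level at $S$ for all these functions. Formula \eqref{split} also defines a surjection $b$ from $\T$ onto the corresponding Hecke algebra of $U$, compatible with base change. For $T\in\T$, put $f=f_S\otimes b(T)$ and $f'=f'_S\otimes T$.

Because of the condition at $u$, only regular rational double cosets contribute to the two integrals below. Their invariants are rational points in a compact subset of $B(\A)$, so there are finitely many. Both integrals thus converge absolutely, and are finite sums of products of local orbital integrals. The functions match at every place, by Proposition \ref{unram}. Moreover $\prod_v\Omega_v(\gamma)=1$ for rational $\gamma$. An invariant that belongs to a hermitian space other than $V$ contributes nothing, by the Hasse principle. Therefore
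\begin{equation}\label{rtf}
\int_{[H]\times[H]}\mathcal{K}_f(h,h')\,dh\,dh'=\int_{[H_1]\times[H_2]}\mathcal{K}_{f'}(h_1,h_2)\eta'(h_2)\,dh_1dh_2.
\end{equation}

An Eisenstein series on $U$ attached to a cuspidal representation of a proper Levi subgroup has the Hecke eigenvalues of an isobaric sum containing some $\rho\boxplus\rho^*$. No discrete parameter has this form. At our level there are finitely many such families, and the cusp forms make up a finite-dimensional space. The argument for $(*)$ applies to $U$. So we can choose $T$ with $T(\Pi)=1$ such that $b(T)$ kills these families, and kills all cusp forms whose base change is not $\Pi$. We also take $T$ divisible by $T_0$.

Each $\Pi_v$ is hermitian, as recalled in the appendix. By Proposition \ref{linear} and \eqref{identity}, equation \eqref{rtf} becomes
\begin{equation}\label{spectral}
\sum_{\pi'}\sum_x\mathcal{P}^S_{\pi'}(\pi'_S(f_S)x,x)=C\prod_{v\in S}\kappa_vJ_{\sigma_v}(f_v).
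\end{equation}
Here $\pi'$ runs over the cuspidal representations with base change $\Pi$ that are spherical outside $S$, and $x$ runs over an orthonormal basis of $\pi'_S$. The representation $\sigma_v$ is the distinguished one with $BC(\sigma_v)=\Pi_v$. If there is none, we read $J_{\sigma_v}$ as zero.

All the $\pi'$ have the same components outside $S$, since base change is injective on Satake parameters. At $u$, local-global compatibility shows that $\pi'_u$ has the cuspidal support of $\sigma_u$. The latter is an irreducible unitary principal series, so $\pi'_u\cong\sigma_u$. By local multiplicity one \cite{AAG}, each $\mathcal{P}^S_{\pi'}$ has $\alpha_u$ as a tensor factor. So both sides of \eqref{spectral} depend on $f_u$ only through the factor $J_{\sigma_u}(f_u)$. By Lemma \ref{regular}, this factor is non-zero for some $f_u$ with regular support. Hence \eqref{spectral} holds for all $f_S$.

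At any level, a test function can act by arbitrary prescribed operators on finitely many non-isomorphic irreducible representations. So $\mathcal{P}^S_\pi=0$ unless $\pi_S\cong\otimes_{v\in S}\sigma_v$, and in that case
$$
\mathcal{P}^S_\pi=C\prod_{v\in S}\kappa_v\cdot\bigotimes_{v\in S}\alpha_v.
$$
The product formula for $\tau$ gives $\prod_{v\in S}|\kappa_v|=1$. Both forms are positive semi-definite, and $C\geq0$ by Proposition \ref{positive}. So $C\prod_{v\in S}\kappa_v=C$.
\end{proof}

It remains to identify the two notions of base change. This is needed exactly when the period of $\pi$ vanishes.

\begin{lemma}\label{compat}
If $\pi_v$ is distinguished, then $BC(\pi_v)=\Pi_v$.
\end{lemma}
\begin{proof}
Both representations are tempered, so it is enough to compare their cuspidal supports. That of $\Pi_v$ is given by the Genestier-Lafforgue parameter of $\pi_v$. This settles the case of a split place.

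Suppose that $v$ is not split, and let $\mathfrak{s}$ be the Bernstein component of $\pi_v$. The Genestier-Lafforgue parameter is compatible with parabolic induction. So on $\mathfrak{s}$ it has the shape described in Theorem \ref{local}(2), possibly with a different constant part. It thus suffices to show that the two agree for one distinguished member of $\mathfrak{s}$.

Choose $f_v$ in the block of $\mathfrak{s}$ with $J_{\pi_v}(f_v)\neq0$. At a split place $w$, choose a unitary supercuspidal representation $\sigma$, and $f_w$ in its block with $J_\sigma(f_w)\neq0$. By Lemma \ref{regular} and weak approximation, there is a regular $\delta\in U(F)$ with $O(\delta,f_v)O(\delta,f_w)\neq0$. At the other places take non-negative functions that are positive at $\delta$. At one of them, shrink the support around $\delta$ until it is regular and no other rational invariant contributes. Then
$$
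\int_{[H]\times[H]}\mathcal{K}_f(h,h')\,dh\,dh'=\prod_xO(\delta,f_x)\neq0,
$$
the product being over all places. By the choice of $f_w$, the operator $R(f)$ has cuspidal image. So there is a cuspidal $\pi'$ with $\mathcal{P}_{\pi'}\neq0$, with $\pi'_v\in\mathfrak{s}$, and with $\pi'_w$ supercuspidal.

The two Galois representations of $\pi'$ are irreducible at $w$. So its base change $\Pi'$ is cuspidal, and is a discrete parameter. Proposition \ref{compare}, for a large enough $S$, shows that $\pi'_v$ is distinguished and that $BC(\pi'_v)=\Pi'_v$. This is the required member of $\mathfrak{s}$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Any vector of $\pi$ is spherical outside a sufficiently large $S$, and we may put any given place into $S$. If some $\pi_v$ is not distinguished, then $\mathcal{P}_\pi=0$ by Proposition \ref{compare}. This proves (2). It also proves (1) when some $\alpha_v$ vanishes.

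Otherwise, Lemma \ref{compat} shows that the formula of Proposition \ref{compare} holds. It remains to change the measures. The Tamagawa measures on $H(\A)$ and $U(\A)$ are the $S$-measures multiplied by $(\Delta_n^S)^{-1}$ and $(\Delta_n^S\Delta_{n+1}^S)^{-1}$ respectively. Hence, on $\pi_S$,
$$
\mathcal{P}_\pi=\frac{\Delta_n^S\Delta_{n+1}^S}{(\Delta_n^S)^2}\,\mathcal{P}^S_\pi
=\frac{\Delta_{n+1}^S}{2^r}\frac{L^S(1/2,\Pi)}{L^S(1,\Pi,\Ad)}\cdot(\Delta_n^S)^{-1}\bigotimes_{v\in S}\alpha_v.
$$
Absorb $(\Delta_n^S)^{-1}$ into the measures at $S$. The local measures on $H$ then multiply to the Tamagawa measure, as required in Section \ref{intro}. By Proposition \ref{unram}, $\alpha_v^\natural$ equals $1$ on spherical unit vectors for $v\notin S$. For $v\in S$, the factor $\mathcal{L}(\pi_v)$ is finite and non-zero, since $\Pi_v$ is tempered. Multiplying and dividing by these factors gives (1). \qed

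\appendix
\section{Base change and $L$-functions}

Let $F$ be a function field, and let $\pi$ be a cuspidal representation of a unitary group in $k$ variables. Fix an isomorphism $\overline{\mathbb{Q}}_\ell\cong\C$. V.~Lafforgue \cite{VL} attaches to $\pi$ a semisimple parameter with values in the $L$-group. Its restriction to $E$ is a $k$-dimensional Galois representation which is conjugate self-dual of sign $(-1)^{k-1}$. By L.~Lafforgue \cite{LL}, this corresponds to an isobaric representation $\Pi$ of $GL_k(\A_E)$, compatibly with the local correspondence at every place. We call $\Pi$ the base change of $\pi$. Its local parameters inherit the sign $(-1)^{k-1}$.

Genestier and Lafforgue \cite{GeL} attach a semisimple local parameter to each $\pi_v$; see \cite[\S2]{GHS} for a summary. It is the semisimplification of the restriction of the global parameter. It is compatible with parabolic induction, and for general linear groups it is the usual semisimplified parameter.

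\begin{proposition}\label{discrete}
If $\pi$ is unramified and tempered at one place, then $\Pi$ is a sum of distinct cuspidal representations, each conjugate self-dual of sign $(-1)^{k-1}$.
\end{proposition}
\begin{proof}
This is a standard argument with Eisenstein series; compare \cite{GaL}. By \cite{LL}, each cuspidal summand of $\Pi$ is a twist of an everywhere tempered representation. The hypothesis therefore forces every summand to be unitary. Let $\rho$ be a summand, with multiplicity $m$.

Regard $\rho|\det|^s\boxtimes\pi$ as a cuspidal representation of a maximal Levi subgroup of a larger unitary group. For large $S$, its intertwining operator is
$$
\frac{L^S(s,\rho\times\Pi^\vee)\,L^S(2s,\rho,\As\otimes\eta^k)}{L^S(1+s,\rho\times\Pi^\vee)\,L^S(1+2s,\rho,\As\otimes\eta^k)}\bigotimes_{v\in S}M_v(s).
$$
The unnormalized operators $M_v(s)$ do not vanish at any $s$, as one sees from sections supported in the open cell. So the global operator has a pole of order at least $m$ at $s=1$. By \cite[IV.1.11, IV.3.12]{MW}, such a pole is simple, and it can occur only if $\rho^*\cong\rho$. Thus $m=1$ and $\rho$ is conjugate self-dual. The pairing on the Galois representation then restricts non-degenerately to each summand, which gives the sign.
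\end{proof}

\begin{proposition}\label{positive}
If $\Pi=\Pi_n\boxtimes\Pi_{n+1}$ is a discrete parameter, then $L^S(1,\Pi,\Ad)$ is finite and positive, and $L^S(1/2,\Pi)$ is finite and non-negative.
\end{proposition}
\begin{proof}
The complex conjugate of $\Pi$ is its Galois conjugate, so both functions are real on the real axis. They tend to $1$ as $s\to\infty$. They are partial $L$-functions of local systems that are pure of weight zero. By Deligne's theorem, they have no zeros in $\operatorname{Re}s>1/2$, and their poles in $\operatorname{Re}s>0$ lie on $\operatorname{Re}s=1$.

Neither has a pole at $s=1$. For the adjoint $L$-function, this is because the summands of each $\Pi_k$ are distinct and of sign $(-1)^{k-1}$. For $L^S(s,\Pi)$, it is because the summands of $\Pi_n$ and $\Pi_{n+1}$ have opposite signs. Both functions are therefore positive for real $s>1/2$.
\end{proof}

\end{document}
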